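\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bS}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\title[Foliations of spheres with an orbifold quotient]{Singular Riemannian foliations of spheres\\ with an orbifold quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the singular Riemannian foliations of round spheres of dimension at least $256$ whose leaf space is a Riemannian orbifold. Such a foliation is polar, or is given by an almost free group action, or is composed of a Clifford foliation and a polar one.
\end{abstract}

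\maketitle

\section{Introduction}

The aim of this paper is to determine the singular Riemannian foliations $\F$ of a unit sphere $\bS^n$ which have closed leaves and whose leaf space $X=\bS^n/\F$ is a Riemannian orbifold. By \cite{LT} these are the \emph{infinitesimally polar} foliations, those which are polar in every slice. All closed foliations of codimension at most two belong to this class.

For foliations by orbits the problem was solved by Gorodski and Lytchak \cite{GL}. They show that the universal orbi-covering of $X$ is a weighted projective space or has constant curvature $1$ or $4$, and they list the representations which occur. Their proof is an induction over fixed point sets of isotropy groups, and this tool is not available for general foliations.

The answer also has to change, because of the following examples of Radeschi \cite{Ra}. A \emph{Clifford system} $C=(P_0,\dots,P_m)$ is a family of anticommuting symmetric involutions of $\R^{2l}$. For $l>m+1$, the map
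\[ \pi_C(x)=(\langle P_0x,x\rangle,\dots,\langle P_mx,x\rangle) \]
sends $\bS^{2l-1}$ onto the unit ball of $\R^{m+1}$. Take a singular Riemannian foliation $\F_0$ of $\bS^m$ and extend it to the ball by homotheties. The preimages of its leaves form the \emph{composed foliation} $\F_0\circ\F_C$. If $\F_0$ is polar, the leaf space is an orbifold. Our main result is that in high dimensions there is nothing else.

\begin{thm}\label{main}
Let $\F$ be a non-polar singular Riemannian foliation of $\bS^n$, $n\geq256$, whose leaves are closed and not all of the same dimension. If $\bS^n/\F$ is a Riemannian orbifold, then $\F=\F_0\circ\F_C$ for a Clifford system $C$ and a polar foliation $\F_0$.
\end{thm}

Without homogeneity, three special cases have been studied in depth. Polar foliations are the subject of the theory of isoparametric submanifolds \cite{Th,St,CCJ,Im}. Regular foliations are classified in \cite{GG2,Wi1,LW}. Closest to Theorem~\ref{main} is Radeschi's theorem that a foliation whose leaf space is a hemisphere of curvature $4$ is given by the fibers of some $\pi_C$ \cite{Ra}. It was then expected that every foliation with a leaf space of curvature $4$ is composed. Gorodski and Radeschi \cite{GR} found two counterexamples on $\bS^{31}$. Theorem~\ref{main} confirms the expectation in high dimensions, with no assumption on the curvature.

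For actions with singular orbits, a non-polar orbifold quotient has dimension at most $5$ \cite{GL}. For foliations the correct bound involves the Radon--Hurwitz number, given by $\rho(l)=8a+2^b$ if $l$ is an odd multiple of $2^{4a+b}$ with $0\leq b\leq3$. Here $n$ is arbitrary.

\begin{thm}\label{bound}
Let $\F$ be a non-polar singular Riemannian foliation of $\bS^n$ whose leaves are closed and not all of the same dimension. If $\bS^n/\F$ is a Riemannian orbifold of dimension $k\geq3$, then $n=2l-1$ is odd and $k\leq\rho(l)+1$.
\end{thm}

The bound is attained for every even $l\neq2,4,8$. The complete classification in high dimensions reads as follows.

\begin{thm}\label{summary}
Let $\F$ be a singular Riemannian foliation of $\bS^n$, $n\geq256$, with closed leaves. Its leaf space is a Riemannian orbifold exactly in the following cases:
\begin{itemize}
\item $\F$ is polar;
\item $\F$ is given by an almost free isometric action of $\mathbf U(1)$ or $\mathbf{SU}(2)$;
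\item $\F=\F_0\circ\F_C$ with $\F_0$ polar.
\end{itemize}
In particular, if $\F$ has codimension two, it is polar or composed.
\end{thm}

The last statement is a counterpart for foliations of Straume's classification of representations of cohomogeneity three \cite{Str}. By \cite{GR}, Theorems~\ref{main} and~\ref{summary} fail for $n=31$. We have not been able to decide the dimensions in between.

\begin{quest}
Does Theorem~\ref{main} hold for $32\leq n\leq255$?
\end{quest}

The paper is organized as follows. Sections~\ref{prel} and~\ref{examples} contain background and the examples. In Section~\ref{good} we show that a good quotient with boundary has constant curvature $g^2$, using a theorem of Burns and Leung \cite{BL}, and we restrict $g$ by means of the cohomology of the leaves. In Section~\ref{antipodal} we study eigenbundles of shape operators over real projective spaces, a method which goes back to \cite{ALP,Ab}. This gives $g\leq2$ and, more importantly, Radon--Hurwitz bounds for the slices. Bad quotients are excluded in Section~\ref{bad}. In Section~\ref{mainstep} we combine these bounds with the classification of isoparametric hypersurfaces and produce the Clifford system. The theorems are deduced in Section~\ref{conclusion}.

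\section{Preliminaries}\label{prel}

\subsection{Leaf spaces and slices}\label{slices}
Let $\sigma:\bS^n\to X$ be the projection and $k=\dim X$. The leaves are the common level sets of a family of homogeneous polynomials \cite{LR}. Hence $-\mathrm{Id}$ permutes them, and a connected submanifold which is everywhere tangent to the leaves lies in one leaf.

We write $\nu_q\subset\R^{n+1}$ for the normal space in $\bS^n$ of the leaf through $q$, and $S_\xi$ for the shape operator in the direction $\xi\in\nu_q$. The space $\nu_q$ carries the \emph{slice foliation} $\F_q$. Along a leaf these foliated spaces form a locally trivial bundle, which models a tube around the leaf \cite{MR}.

\emph{In Sections~\ref{good} to~\ref{mainstep}, and in the rest of this section, we assume that $X$ is a Riemannian orbifold, that $k\geq2$ and that $\F$ has singular leaves.}

Then all $\F_q$ are polar, $X$ has curvature at least $1$ and non-empty boundary, and horizontal geodesics project to orbifold-geodesics \cite{LT}. If $k\geq3$, then $X$ is good and its universal orbi-covering $\tilde X$ is diffeomorphic to a sphere \cite[Theorem~1.5]{GL}. For every $k\geq2$ there are no exceptional leaves and $X$ is a Coxeter orbifold \cite[Corollary~1.7, Theorem~1.8]{Ly}. Thus $\sigma$ is a fiber bundle over the interior of $X$, and $\nu_q/\F_q$ is the tangent cone of $X$ at $\sigma(q)$.

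The topological space $X$ is simply connected. So either $X=\tilde X/W$ for a finite reflection group $W\neq1$ on a sphere $\tilde X$, or $X$ is a bad $2$-orbifold. In the second case $X$ is a disc with one corner, or with two corners of different angles.

\subsection{Polar foliations}\label{polar}
The polar foliation $\F_q$ has a section $\mathfrak a\subset\nu_q$ and a Weyl group acting on $\mathfrak a$. Each mirror $\alpha$ has a multiplicity $m_\alpha\geq1$ and a curvature space $\mathfrak p_\alpha$ of that dimension, and $\nu_q=\mathfrak a\oplus\bigoplus\mathfrak p_\alpha$. An orthogonal splitting of $\mathfrak a$ which is invariant under the Weyl group extends to a splitting of $\F_q$ \cite{PT}. We need the following facts about the irreducible factors.

\begin{enumerate}
\item A factor of rank at least $3$ comes from a symmetric space \cite{Th}. In particular, the multiplicity is $1$, $2$ or $4$ in type $A_3$, and $1$ or $2$ in type $D_4$.
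\item A factor of rank $2$ has $h=3$, $4$ or $6$ mirrors, whose multiplicities alternate between two values $m_1\leq m_2$. If $h=3$, then $m_1=m_2\in\{1,2,4,8\}$. If $h=6$, then $m_1=m_2\leq2$ \cite{Mu,Ab}.
\item If $h=4$, then $(m_1,m_2)$ is $(2,2)$ or $(4,5)$, or else $m_1\leq\rho(m_1+m_2+1)$ \cite{St}. If moreover $m_2\geq10$, this gives $m_2\geq2m_1-1$, and then the leaves in the unit sphere are the level sets of $|\pi_C|$ for a Clifford system with $m=m_1$ \cite{CCJ,Im}.
\end{enumerate}

\subsection{Focal points}\label{focal}
Let $X=\tilde X/W$ be good. By (2), the multiplicities of the faces of $X$ define a $W$-invariant function $m_\alpha$ on the set of mirrors of $\tilde X$. Put $\mathbf m=\sum m_\alpha$.

Let $\gamma$ be a horizontal geodesic starting on a regular leaf $L$, and let $\tilde\gamma$ be a corresponding geodesic of $\tilde X$. The variations of $\gamma$ through horizontal geodesics with the same projection define an isotropic subspace $\mathcal W$ of the symplectic space of normal Jacobi fields. The reduction $\mathcal W^\perp/\mathcal W$ is the space of normal Jacobi fields along $\tilde\gamma$. The multiplicity of $t$ as a focal time of $L$ is its multiplicity as a conjugate time of $\tilde\gamma$, plus the multiplicities of the mirrors through $\tilde\gamma(t)$. For all this see \cite{Wi2,LT,Wie}.

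On the other hand, $t\in(0,\pi)$ is a focal time if and only if $\cot t$ is an eigenvalue of $S_{\dot\gamma(0)}$, and $\pi$ is a focal time of multiplicity $k-1$. So there are $n-1$ focal times in $(0,\pi]$, counted with multiplicity.

\section{The examples}\label{examples}

\subsection{Clifford systems}\label{clifford}
We recall some facts from \cite{FKM}. A Clifford system $(P_0,\dots,P_m)$ on $\R^{2l}$ exists if and only if $m\leq\rho(l)$. We identify its span $\R_C$ with $\R^{m+1}$. A unit vector $P\in\R_C$ has two eigenspaces $E_\pm(P)$ of dimension $l$, which are exchanged by every non-zero $Q\perp P$.

Let $l>m+1$. The level sets of $|\pi_C|$ form an isoparametric family with focal manifolds $M_+=\{\pi_C=0\}$ and $M_-=\{|\pi_C|=1\}$. The normal space of $M_+$ at $q$ is $\R_Cq$, and
\begin{equation}\label{ray}
\pi_C(\cos t\,q+\sin t\,Pq)=\sin(2t)\,P .
\end{equation}
The manifold $M_-$ is the disjoint union of the unit spheres of the spaces $E_+(P)$. Its normal space at $y\in E_+(P)$ is
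\begin{equation}\label{normal}
N_y=E_-(P)\cap\{Qy: Q\perp P\}^\perp ,
\end{equation}
which has dimension $l-m$.

\begin{lem}\label{span}
Let $l>2m$ and let $y\in E_+(P)$ be a unit vector. Then $E_+(P)$ is spanned by the spaces $N_\eta$, where $\eta$ runs over the unit vectors of $N_y$. In particular, $\R_C$ is determined by $M_-$.
\end{lem}

\begin{proof}
Each $\eta$ lies in $E_+(-P)$, so $N_\eta$ is the orthogonal complement of $\{Q\eta:Q\perp P\}$ in $E_+(P)$. Suppose that $0\neq v\in E_+(P)$ is orthogonal to all $N_\eta$. Then for each $\eta$ we have $v=Q\eta$, hence $\eta=Qv/|Q|^2$, for some $Q\perp P$. This gives $l-m\leq m$, a contradiction.
\end{proof}

\subsection{Composed foliations}\label{composed}
The fibers of $\pi_C$ form a foliation whose leaf space is the hemisphere $\bS^{m+1}_+(\frac12)$ \cite{Ra}. The choice $m=\rho(l)$ gives equality in Theorem~\ref{bound}. If $\F_0$ is polar, the leaf space of $\F_0\circ\F_C$ is the quotient of a hemisphere of curvature $4$ by the Weyl group of $\F_0$, hence an orbifold.

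\subsection{Exceptions in low dimensions}
The actions of $\mathbf{Spin}(9)$ and of $\mathbf{Spin}(9)\cdot\mathbf{SO}(2)$ on $\bS^{31}$ have quotients of curvature $4$ and are not composed \cite{GR}. There are also actions on $\bS^6$, $\bS^{12}$ and $\bS^{24}$ whose quotient is a disc with one corner \cite{Str,GL}.

\section{Good orbifold quotients}\label{good}

In this section $X=\tilde X/W$ is good and $n$ is arbitrary.

\subsection{Constant curvature}
A complex structure on $T\tilde X$ is called \emph{adapted} if $s+it\mapsto t\dot\gamma(s)$ is holomorphic for every geodesic $\gamma$. We construct one by continuing the geodesic flow to imaginary time, as in \cite{LS,HK}. For quotients by free actions the analogous result is due to Aguilar \cite{Ag}.

\begin{lem}\label{tube}
There is an adapted complex structure on all of $T\tilde X$.
\end{lem}

\begin{proof}
Identify the tangent space of $T\tilde X$ at $v$ with the space of Jacobi fields along $\gamma_v$. Let $\Lambda_v(t)$ be the space of complex Jacobi fields vanishing at time $t$. For $|v|=1$, the normal fields in $\Lambda_v(t)$ form the complexification of a Lagrangian subspace. They are therefore described by an equation
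\[ J'(0)-iJ(0)=\Theta_v(t)\,\big(J'(0)+iJ(0)\big), \]
where $\Theta_v(t)$ is unitary and smooth in $(v,t)$.

On $\bS^n$ the corresponding operator is $z\cdot\mathrm{Id}$ with $z=e^{2it}$. This defines a rational family of complex Lagrangians. For $|z|<1$ they are positive with respect to the Hermitian form $|J'+iJ|^2-|J'-iJ|^2$, which is a multiple of the symplectic pairing of $J$ and $\bar J$. Rationality and positivity pass to the reduction $\mathcal W^\perp/\mathcal W$. So if $v$ is not based on a mirror, then $\Theta_v$ is a rational function of $z$ and has norm less than $1$ for $|z|<1$. In particular it is $\pi$-periodic and has no negative Fourier coefficients.

By continuity, the last statement holds for all unit vectors $v$. Thus $\Theta_v(t)$ extends holomorphically to $\operatorname{Im}t>0$, and the extension is smooth in $(v,t)$ up to the real axis. Its norm is less than $1$ for $\operatorname{Im}t>0$. Otherwise $\Theta_v(t)u$ would be constant for some $u\neq0$, by the maximum principle, and a non-zero Jacobi field would vanish at all times.

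We add the tangential field $(s-t)\dot\gamma_v(s)$ and rescale $v$. This defines $\Lambda_v(t)$ for all $v\neq0$ and $\operatorname{Im}t\geq0$, and $\Lambda_v(i)\cap\overline{\Lambda_v(i)}=0$.

Next we extend $\Lambda(i)$ over the zero section. For real $t$ and small $|tv|$, the space $\Lambda_v(t)$ is given by $J(0)=-t\,b(tv)J'(0)$, where $b$ is smooth and $b(0)=\mathrm{Id}$. Let $b_j$ be the part of degree $j$ of the fiberwise Taylor series of $b$. For unit $v$, Schwarz reflection extends $t\mapsto b(tv)$ holomorphically to a fixed disc $|t|\leq\epsilon$, smoothly in $v$. By Cauchy's estimates, every $C^r$-norm of $b_j$ on the unit tangent bundle is $O(\epsilon^{-j})$. Hence $\sum i^jb_j$ is smooth near the zero section. So $\Lambda(i)$ is smooth and complementary to its conjugate on all of $T\tilde X$.

For real $t$ the distribution $\Lambda(t)$ is involutive, being the image of the vertical distribution under the geodesic flow. By analytic continuation $\Lambda(i)$ is involutive. It is therefore the $(0,1)$-bundle of a complex structure. This structure is adapted because $\Lambda_v(i)$ contains $(s-i)\dot\gamma_v(s)$.
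\end{proof}

\begin{prop}\label{round}
The sphere $\tilde X$ has constant curvature $g^2$ for a positive integer $g$, and
\begin{equation}\label{count}
n-1=ge,\qquad\text{where } e=k-1+\mathbf m .
\end{equation}
\end{prop}

\begin{proof}
The geodesics of $X$ are closed and $W$ is finite, so the geodesics of $\tilde X$ are closed. On a sphere this implies that they all have the same least period. This is proved in \cite{GG1} for $k=2$, in \cite{Di} for $k=3$ and in \cite{RW} for $k\geq4$. A metric with an adapted complex structure is real analytic \cite{Le}. Burns and Leung show that an analytic Zoll sphere with an adapted complex structure on its whole tangent bundle is round \cite[Theorem~3.1]{BL}.

Their definition of a Zoll metric also asks that geodesics be simple. For $k=2$ this is part of \cite{GG1}. For $k\geq3$ it follows from the first half of their own proof, as we now explain. Using only that the geodesic flow is a free circle action on the unit tangent bundle, they compactify $T\tilde X$ by the manifold $\mathcal D$ of oriented geodesics. The result is a projective manifold in which $\mathcal D$ is an ample divisor generating $H^2$.

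Each geodesic closes up to an immersed rational curve which meets $\mathcal D$ twice. The degree of its normal bundle is the number of conjugate points in one period. The prime closed geodesics have index $k-1$, since their iterates have higher index and $k-1$ is the first degree in which the free loop space of $\tilde X$ has homology relative to the constant loops. So this number is $2k-2$, and $c_1=k[\mathcal D]$. By \cite{KO} the compactification is a quadric with hyperplane section $\mathcal D$. Our curves are then immersed of degree two, hence embedded, and the geodesics are simple.

Thus $\tilde X$ is round, of some curvature $g^2$. The antipode of a regular point of $\bS^n$ is regular, so $\pi$ is a conjugate time by Subsection~\ref{focal}. Hence $g$ is an integer. Counting the focal times in $(0,\pi]$ gives \eqref{count}.
\end{proof}

From now on $W$ is a linear reflection group on $\R^{k+1}$, and $X$ is a spherical chamber.

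\subsection{Cohomology of the leaves}
All coefficients are in $\Z_2$. The interior of $X$ is contractible, so all regular leaves $L$ have the same cohomology ring $H$. Let $s_i$ be the reflections in the faces of $X$ and let $\ell$ be the word length in $W$. Let $L_I$ be a leaf over a point which lies exactly on the faces $i\in I$. The slice theorem gives a bundle $p_I:L\to L_I$, whose fiber is a regular leaf of the slice foliation. For $I=\{i\}$ this is a sphere bundle $p_i$. We put $\partial_i=p_i^*p_{i!}$, where $p_{i!}$ is integration along the fiber. Then $\partial_i^2=0$. These operators play the role of the divided differences of \cite{De}.

Suppose that a geodesic of $X$ hits the faces $i_1,\dots,i_r$, one at a time. Its broken horizontal lifts with a given initial point form an iterated sphere bundle $K$, the Bott--Samelson manifold \cite{BS}. The operator $\partial_{i_1}\cdots\partial_{i_r}$ is pull-back by the endpoint map followed by integration over $K$. For a segment joining opposite chambers of a polar foliation, the endpoint map from $K$ to the leaf has degree one \cite{HPT}.

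Applied to slices of rank two, this gives the braid relations. So we have operators $\partial_w$ for $w\in W$, with $\partial_v\partial_w=\partial_{vw}$ if $\ell(vw)=\ell(v)+\ell(w)$, and $\partial_v\partial_w=0$ otherwise. Applied to an arbitrary slice, it gives $\partial_{w_I}=p_I^*p_{I!}$, where $w_I$ is the longest element of the group generated by the $s_i$, $i\in I$. Let $w_0$ be the longest element of $W$.

\begin{lem}\label{class}
There is a class $c\in H$ of degree $\mathbf m$ with $\partial_{w_0}c=1$.
\end{lem}

\begin{proof}
Fix a generic point $p\in\bS^n$ and let $\mathcal P$ be the space of paths from $p$ to $L$. Since $X$ is a finite quotient of a round sphere, the energy is a perfect Morse function on $\mathcal P$ \cite[Theorems~B and~D]{Wie}. The shortest geodesic of $\tilde X$ from $\sigma(p)$ to $w_0\sigma(L)$ has no conjugate points and crosses each mirror once. Its horizontal lift is therefore a critical point of index $\mathbf m$, and its Bott--Samelson manifold $K$ is a linking cycle for this critical point. By perfectness, $[K]\neq0$ in $H_{\mathbf m}(\mathcal P)$.

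The endpoint map $\mathcal P\to L$ has fiber $\Omega\bS^n$, and $\mathbf m\leq n-2$ by \eqref{count}. Hence the image of $[K]$ in $H_{\mathbf m}(L)$ is non-zero. Any class $c$ with value $1$ on it will do.
\end{proof}

\begin{lem}\label{basis}
The map $p_I^*$ is injective with image $\bigcap_{i\in I}\ker\partial_i$. The intersection $B$ of all the kernels $\ker\partial_i$ is a subring, and $H$ is a free $B$-module with basis $\partial_wc$, $w\in W$.
\end{lem}

\begin{proof}
The class $c_I=\partial_{w_Iw_0}c$ satisfies $p_{I!}c_I=1$, so $p_I^*$ is injective. The Gysin sequence then gives $\ker\partial_i=\operatorname{im}p_i^*$. This is a subring over which $\partial_i$ is linear. If $\partial_ia=0$ for all $i\in I$, it follows that $a=\partial_{w_I}(ac_I)$ lies in the image of $p_I^*$. Conversely, this image equals the image of $\partial_{w_I}$, which is killed by $\partial_i$ for $i\in I$.

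Given $a\neq0$, choose $w$ of maximal length with $b=\partial_wa\neq0$. Then $b\in B$. Subtracting $b\,\partial_{w^{-1}w_0}c$ from $a$ makes $\partial_wa$ vanish and does not change $\partial_va$ for any other $v$ with $\ell(v)\geq\ell(w)$. By induction, the classes $\partial_wc$ generate $H$. In a relation $\sum b_w\partial_wc=0$, take a shortest $w$ with $b_w\neq0$ and apply $\partial_{w_0w^{-1}}$. This gives $b_w=0$, so there are no relations.
\end{proof}

\begin{prop}\label{power}
Either $g\leq2$, or $g$ is divisible by $4$.
\end{prop}

\begin{proof}
We use the Leray spectral sequence of $\sigma$. By Lemma~\ref{basis}, its coefficient sheaf is a subsheaf of the constant sheaf $H$. The stalk at a point of type $I$ is spanned over $B$ by those $\partial_wc$ for which $\ell(s_iw)<\ell(w)$ for all $i\in I$. Let $X_w$ be the union of the closed faces $i$ with $\ell(s_iw)>\ell(w)$. Then
\[ E_2=\bigoplus_{w\in W}H^*(X,X_w)\otimes B\,\partial_wc . \]
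Now $X$ is a disc, $X_{w_0}$ is empty, $X_1=\partial X$, and all other $X_w$ are contractible. So $E_2$ consists of $B$ in column $0$ and of $Bc\iota$ in column $k$, where $\iota$ generates $H^k(X,\partial X)$. Write $d_kb=D(b)\,c\iota$. The spectral sequence is multiplicative, so $D$ is a derivation of $B$. It has degree $-e$.

The limit is $H^*(\bS^n)$. Hence the cokernel of $D$ is concentrated in degree $n-k-\mathbf m=(g-1)e$. We thus find $b_j\in B$ of degree $je$, for $0\leq j<g$, with $b_0=1$ and $Db_j=b_{j-1}$. For $0<j<g$ the product $b_jb_{g-j}$ has degree $n-1>\dim L$. Therefore
\[ 0=D^g(b_jb_{g-j})=\binom gj \quad\text{in }\Z_2 . \]
If $g>2$, the cases $j=1$ and $j=2$ show that $4$ divides $g$.
\end{proof}

\section{Antipodal leaves}\label{antipodal}

We keep the notation of Section~\ref{good} and assume that $g$ is even. By \eqref{count}, $n+1=2l$ with $l=1+ge/2$. The geodesics of $\tilde X$ are $\pi$-periodic, so $-\mathrm{Id}$ preserves every leaf.

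\subsection{Bundles over projective spaces}
Let $L$ be the leaf over a point $x\in\tilde X$, and let $\delta$ be its codimension. At time $\pi/2$ all geodesics from $x$ meet in one point, which is $x$ or $-x$. Let $L^*$ be the leaf over this point. It has codimension $\delta$ as well. Every unit normal vector of $L$ is a point of $L^*$, and conversely. So the unit normal bundle
\[ \U=\{(q,\xi): q\in L,\ \xi\in\nu_q,\ |\xi|=1\} \]
of $L$ is also the unit normal bundle of $L^*$, with projection $(q,\xi)\mapsto\xi$. The differential of this projection has kernel $\ker S_\xi$. Hence $\nu_\xi=\R q\oplus\ker S_\xi$.

Fix $q$, and let $T^+(\xi)$ be the sum of the eigenspaces of $S_\xi$ with positive eigenvalues. Then
\begin{equation}\label{split}
\R^{2l}=\nu_q\oplus\nu_\xi\oplus T^+(\xi)\oplus T^+(-\xi).
\end{equation}
Thus $T^+$ is a vector bundle of rank $l-\delta$ over the unit sphere $S(\nu_q)$. The subspaces $\nu_\xi=\nu_{-\xi}$ form a vector bundle $\N$ over the projective space $P(\nu_q)$. We write $\lambda$ for the tautological line bundle.

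\begin{lem}\label{adams}
Let $f:S^j\to S(\nu_q)$ be an odd map. Suppose that $f^*T^+$ is trivial and that the pull-back of $\N$ to $\R P^j$ is isomorphic to $\delta\lambda$. Then $j<\rho(l)$.
\end{lem}

\begin{proof}
Let $u_i$ be a frame of $f^*T^+$. The vectors $u_i(y)\pm u_i(-y)$ identify the sum of the last two terms of \eqref{split} with $(l-\delta)(\R\oplus\lambda)$. Hence $l(\R\oplus\lambda)$ is trivial over $\R P^j$. By \cite{Ad}, $l\lambda$ is stably trivial over $\R P^j$ only if $j<\rho(l)$.
\end{proof}

Note that $f^*T^+$ is always trivial if $j<\delta-1$.

\begin{prop}\label{four}
If $g$ is even, then $g=2$.
\end{prop}

\begin{proof}
Otherwise $4$ divides $g$ by Proposition~\ref{power}, so $l$ is odd and $\rho(l)=1$. Let $L$ be regular. The normal bundle of $L^*$ has a frame of basic vector fields, and these are odd because $-\mathrm{Id}$ preserves every leaf. So $\N\cong k\lambda$. Lemma~\ref{adams} with $j=1$ gives a contradiction, once we know that $T^+$ is orientable along a great circle of $S(\nu_q)$. This is clear for $k\geq3$.

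Let $k=2$, so that $\U=L\times S^1$. Let $\mathcal V_j$ be the bundle over $\U$ spanned by the $L$-Jacobi fields which vanish at some time in $(j\pi/g,(j+1)\pi/g)$. The map $(q,\xi)\mapsto(q,-\xi)$ is homotopic to the identity and pulls $\mathcal V_0$ back to $\mathcal V_{-1}$. Hence $\mathcal V_0\cong\mathcal V_{-1}$. The geodesic flow at time $j\pi/g$ maps $\U$ diffeomorphically onto the unit normal bundle of a regular leaf. Arguing at that leaf, we see that $\mathcal V_j\cong\mathcal V_{j-1}$ and that the fields vanishing at time $j\pi/g$ form a trivial line bundle.

The bundle $T^+$ corresponds to the focal times in $(0,\pi/2)$. It is thus a sum of $g/2$ copies of $\mathcal V_0$ and of trivial line bundles. As $g/2$ is even, it is orientable.
\end{proof}

\subsection{Bounds for the slices}
From now on $g=2$, and $L^*$ lies over $-x$. We identify mirrors with their normal lines and put
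\[ d(V)=\dim V+\sum_{\alpha\subset V}m_\alpha \]
for every subspace $V\subset\R^{k+1}$. Then $d(\R^{k+1})=l+1$ and $d(x^\perp)=\delta$.

The tangent cones of $X$ at the images of $L$ and of $L^*$ are both equal to $x^\perp/W_x$, where $W_x$ is the stabilizer of $x$. A geodesic which leaves $x$ with velocity $v$ reaches $-x$ with velocity $-v$. So for $(q,\xi)\in\U$, \emph{the vectors $\xi\in\nu_q$ and $q\in\nu_\xi$ have the same image in this cone}.

Let $Z\subset\U$ be a submanifold defined by a condition on this common image, and invariant under $(q,\xi)\mapsto(q,-\xi)$. Then $Z$ is a subbundle for both projections of $\U$. Its normal space at $(q,\xi)$ can be computed in either fiber. We obtain an isomorphism $A_\xi$ from the normal space of $Z\cap S(\nu_q)$ at $\xi$ to the normal space of $Z\cap S(\nu_\xi)$ at $q$. The involution $(q,\xi)\mapsto(q,-\xi)$ acts as $-\mathrm{Id}$ on the first fiber and as the identity $\nu_\xi\to\nu_{-\xi}$ on the second. Therefore
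\begin{equation}\label{odd}
A_{-\xi}=-A_\xi .
\end{equation}

\begin{lem}\label{reducible}
Let $x^\perp=V_1\oplus\dots\oplus V_s$, $s\geq2$, be an orthogonal splitting into non-zero $W_x$-invariant subspaces. Then
\[ \sum_i d(V_i)-\max_i d(V_i)\leq\rho(l). \]
\end{lem}

\begin{proof}
The splitting induces splittings $\nu_q=\bigoplus\nu_i$ and $\N=\bigoplus\N_i$, with summands of rank $d(V_i)$. Let $Z$ be the set where the common image has no $V_i$-component. Then $A_\xi$ maps $\nu_i$ onto the fiber of $\N_i$. By \eqref{odd},
\begin{equation}\label{summand}
\N_i\cong\nu_i\otimes\lambda\quad\text{over } P(\nu_q\cap\nu_i^\perp).
\end{equation}
Put $j=\delta-\max d(V_i)-1$. Each of the projective spaces in \eqref{summand} contains a linear $\R P^j$, and all linear embeddings of $\R P^j$ in $P(\nu_q)$ are isotopic. Hence $\N\cong\delta\lambda$ over $\R P^j$, and Lemma~\ref{adams} applies.
\end{proof}

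\begin{lem}\label{multiplicity}
A mirror in an irreducible factor of $W$ of rank at least $2$ has multiplicity at most $\max\{9,\rho(l)-1\}$.
\end{lem}

\begin{proof}
By Subsection~\ref{polar} it suffices to consider two faces which meet at an angle $\pi/4$ and have multiplicities $m_1\leq m_2$, $m_2\geq10$. As $k\geq2$, there is a point $x$ which lies on exactly these two faces. Then $\nu_q=\nu_0\oplus\nu_1$, where $\F_q$ is trivial on $\nu_0$ and is given on $\nu_1$ by a Clifford system $(P_0,\dots,P_{m_1})$. Accordingly $\N=\N_0\oplus\N_1$.

The focal manifold $M_+\subset S(\nu_1)$ is a deformation retract of the complement of $M_-$, which has codimension $m_2+1$. So it is $(m_2-1)$-connected, and there is an odd map $S^{m_2}\to M_+$. In view of Lemma~\ref{adams} and \eqref{summand}, it is enough to show that $\N_1\cong\nu_1\otimes\lambda$ over $M_+/\pm$.

For $y\in M_+$, the plane $\mathfrak a(y)$ spanned by $y$ and $P_0y$ is a section. Put
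\[ \xi(y,\theta)=\cos\theta\,y+\sin\theta\,P_0y . \]
This curve crosses the four mirrors of $\mathfrak a(y)$ at the times $\theta_i=i\pi/4$, $0\leq i\leq3$. The curvature space $\mathfrak p_i(y)$ is the orthogonal complement of $\partial_\theta\xi$ in the normal space of the focal manifold at $\xi(y,\theta_i)$. Over $M_+/\pm$ we get a splitting $\nu_1=\mathfrak a\oplus\bigoplus\mathfrak p_i$ of the trivial bundle, with $\mathfrak a\cong2\lambda$.

Now view $q$ as a point in the fiber of $\N_1$ at $\xi(y,\theta)$. We apply \eqref{odd} within the part of $\U$ where $\xi\in\nu_1$, taking for $Z$ the two bundles of focal manifolds. The point $q$ moves through the chamber exactly as $\xi$ does. For $\theta$ between the $\theta_i$ it is regular and lies in a unique section $\mathfrak a'(y,\theta)$. In a local trivialization of the slice foliations, it crosses a focal manifold at time $\theta_i$ with the non-zero normal velocity $A_\xi\partial_\theta\xi$. Hence $\mathfrak a'$ extends continuously to $\theta_i$, where it is spanned by $q$ and $A_\xi\partial_\theta\xi$, and $q$ crosses the four mirrors of $\mathfrak a'$ in turn.

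Let $\mathfrak p_i'(y,\theta)$ be the curvature space of the mirror which is crossed at time $\theta_i$. These spaces form vector bundles over $(M_+/\pm)\times[0,3\pi/4]$. At $\theta=\theta_i$ the map $A_\xi$ induces an isomorphism $\mathfrak p_i\otimes\lambda\cong\mathfrak p'_i$. By homotopy invariance there is such an isomorphism at $\theta=0$ too. There $\mathfrak a'$ is trivial, because $q$ and $A_yP_0y$ are even in $y$. So $\N_1=\mathfrak a'\oplus\bigoplus\mathfrak p_i'\cong\nu_1\otimes\lambda$.
\end{proof}

\section{Special two-dimensional case}\label{bad}

\begin{prop}\label{nobad}
If $n\geq256$, then $X$ is a good orbifold.
\end{prop}

\begin{proof}
Otherwise $X$ is a disc with two boundary points of angles $\pi/a$ and $\pi/b$, where $a<b$ belong to $\{1,2,3,4,6\}$, and with no other corners. Let $L_a$ and $L_b$ be the leaves over these points, and let $\bar m$ be the mean of the multiplicities of the two sides. The two leaves have codimensions $2+a\bar m$ and $2+b\bar m$.

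There is a smooth function on the orbifold $X$ whose only critical points are non-degenerate extrema at the two points. Its lift shows that $\bS^n$ is the union of the normal disc bundles of $L_a$ and $L_b$. M\"unzner proved that for any such decomposition, with fiber spheres of dimensions $p_1$ and $p_2$, one has $n-1\leq3(p_1+p_2)$ \cite{Mu}. So
\[ 255\leq3\big(2+(a+b)\bar m\big). \]
This gives $\bar m>8$. By Subsection~\ref{polar}, neither $a$ nor $b$ is $3$ or $6$. The pair $(1,4)$ is impossible as well, since there the two multiplicities would be equal. Hence $(a,b)$ is $(1,2)$ or $(2,4)$, and $\bar m>13$.

Put $l=1+a\bar m$. Then $L_a$ has codimension $l+1$ and $L_b$ has codimension $2l$. Each of them is a deformation retract of the complement of the other. So $L_a$ is $(2l-2)$-connected and $L_b$ is $(l-1)$-connected. By Alexander duality, $H^l(L_b;\Z_2)\neq0$.

We will find a vector bundle of rank $l$ with $w_l\neq0$ over an $(l-1)$-connected complex. By the Hurewicz theorem there is then such a bundle over $S^l$. This forces $l\leq8$ \cite{Mi}, a contradiction.

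If $(a,b)=(1,2)$, the normal bundle of $L_b$ is a sum of two bundles $E_\pm$ of rank $l$. The sphere bundle of $E_+$ is a leaf over the boundary, so it is diffeomorphic to $L_a$. The Gysin sequence gives $w_l(E_+)\neq0$, as required.

Let $(a,b)=(2,4)$. The slices of $L_b$ are given by Clifford systems on $\R^{2l}$, where $m$ is the smaller multiplicity and $l>2m$. By Lemma~\ref{span} their spans form a vector bundle $\mathcal C$ over $L_b$. Its sphere bundle $Y$ carries the two eigenbundles $E_\pm$. The sphere bundle of $E_+$ is the bundle of focal manifolds $M_-$, so it is a leaf $L'$ over the side of larger multiplicity. Moving along this side to the other corner, we see that $L'$ is an $S^m$-bundle over $L_a$. We also see that the normal bundle $N$ of the singular stratum along $L'$ is pulled back from $L_a$.

Thus $H^l(L';\Z_2)=0$, while $H^l(Y;\Z_2)\neq0$ by the Gysin sequence of $\mathcal C$. Again $w_l(E_+)\neq0$. Let $\iota:S^m\to L'\to Y$ be the inclusion of a fiber over $L_a$, followed by the projection. This map is $(l-1)$-connected, and so is its mapping cone $Y'$.

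The bundles $E_+\oplus E_-$ and $\mathcal C$ come from $L_b$, the bundle $N$ comes from $L_a$, and $E_-\oplus\R\cong N\oplus\mathcal C$ over $L'$ by \eqref{normal}. Hence $\iota^*E_+$ is stably trivial, and trivial because $l>m$. So $E_+$ extends to $Y'$, and the extension has $w_l\neq0$.
\end{proof}

\section{Main step}\label{mainstep}

In this section $X$ is good of curvature $4$, and $n=2l-1$ with $l>128$. We put $R=\rho(l)$ and represent points of $\tilde X$ by unit vectors of $\R^{k+1}$. For a $W$-invariant subspace $U$, let $Q_U$ be the function on $\bS^n$ induced by the squared length of the $U$-component.

\begin{lem}\label{quartic}
There is a $W$-irreducible subspace $V$ with $d(V^\perp)\leq R+1$. If $d(V^\perp)\geq2$, then $Q_{V^\perp}=|\pi_C|^2$ for a Clifford system $C$.
\end{lem}

\begin{proof}
A geodesic which first meets the mirror $\alpha$ at time $t$ meets it again at time $t+\pi/2$, and $\cot t+\cot(t+\pi/2)=2\cot2t$. By Subsection~\ref{focal}, the mean curvature vector of the regular leaves is therefore the lift of $-\nabla\log\prod|\langle\alpha,\cdot\rangle|^{m_\alpha}$. For $Q=Q_U$ this gives
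\[ |\nabla Q|^2=16\,Q(1-Q),\qquad \Delta Q=8\big(d(U)-(l+1)Q\big) \]
on the regular part of $\bS^n$. The function $Q$ is Lipschitz and the singular set has codimension at least $2$. So the second equation holds weakly on $\bS^n$, and $Q$ is smooth.

Suppose that $2\leq d(U)\leq d(U^\perp)$. The level sets of $Q$ then form an isoparametric family. Its focal manifolds $\{Q=0\}$ and $\{Q=1\}$ have codimensions $d(U)$ and $d(U^\perp)$, and their distance is $\pi/4$. Since $d(U)+d(U^\perp)=l+1$, fact (3) of Subsection~\ref{polar} shows that $Q=|\pi_C|^2$ and $d(U)\leq R+1$.

So $d(U)$ and $d(U^\perp)$ never both exceed $R+1$. If all irreducible summands of $\R^{k+1}$ had $d\leq R+1$, some sum $U$ of them would satisfy $R+2\leq d(U)\leq2R+2$. This is impossible, since $l>3R+2$. Any irreducible summand $V$ with $d(V)>R+1$ has the required properties.
\end{proof}

\begin{prop}\label{line}
The subspace $V$ is a line.
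\end{prop}

\begin{proof}
Put $d=d(V)$, so that $d\geq l-R$. From $l>128$ and the definition of $\rho$ we get the following lower bounds.
\[ \begin{array}{|c|c|c|c|c|c|}
\hline
R & \text{any} & \geq9 & \geq11 & \geq13 & \geq19\\
\hline
d & \geq128 & \geq135 & \geq180 & \geq239 & >R^2\\
\hline
\end{array} \]
Suppose that $r=\dim V\geq2$, and put $\bar R=\max\{R,12\}$. By Lemma~\ref{multiplicity}, all multiplicities in $V$ are less than $\bar R$. We go through the possible Coxeter diagrams of $V$. By Subsection~\ref{polar}, their labels are $3$, $4$ or $6$.

Deleting a node determines a vertex $x\in V$ of the chamber. The space $x^\perp$ is the sum of $V^\perp$ and of the spans of the remaining components. Subsection~\ref{polar} applies to these components, and Lemma~\ref{reducible} applies to the splitting.

\emph{Rank $2$ or $3$.} For $r=2$ we have $d\leq4\bar R$. For $r=3$ we have $d\leq3(\bar R+16)$. Both bounds contradict the table.

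\emph{Types $A_r$, $B_r$, $D_r$ with $r\geq4$.} The diagram properly contains $A_3$, whose multiplicity $\mu$ is $1$, $2$ or $4$. Let $a\geq1$ be the largest integer with
\[ d(A_a)=a+\mu\,a(a+1)/2\leq\bar R . \]
We claim that
\begin{equation}\label{upper}
d\leq(a+3)\big(\bar R+\mu(a+2)\big).
\end{equation}
In type $A_r$, Lemma~\ref{reducible} gives $r\leq2a+2$. So $d\leq(a+1)(2+\mu(2a+3))$, and \eqref{upper} follows from $2+\mu(a+1)\leq\bar R$.

In the other two types $d=r(u+\mu(r-1))$. Here $u=1$ for $D_r$, and $u-1$ is the second multiplicity for $B_r$, so $u\leq\bar R$. This gives \eqref{upper} if $r\leq a+3$. Otherwise put $b=r-a-2\geq2$ and delete the node which leaves $A_{a+1}$ together with $B_b$ or $D_b$. Lemma~\ref{reducible} gives $b(u+\mu(b-1))\leq\bar R$. Hence
\[ d\leq(a+2+b)\big(\bar R/b+\mu(a+2)\big), \]
and this implies \eqref{upper} because $\mu b\leq\bar R$.

For $R\leq12$ and $\mu=1,2,4$ we have $a=3,2,1$, and \eqref{upper} gives $d\leq102$. For $R\leq18$ we have $a\leq4,3,2$, and $d\leq170$. For $R\geq19$ we have $a+3\leq R/2$ and $\mu(a+2)\leq R$, so $d\leq R^2$. Each bound contradicts the table.

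\emph{Type $F_4$.} Both multiplicities belong to $\{1,2,4,8\}$. By fact (3) their sum is at most $9$. So $d\leq4+12\cdot9<128$.

\emph{Types $E_6$, $E_7$, $E_8$.} These contain $D_4$, so the multiplicity $\mu$ is at most $2$. Only three cases have $d\geq128$.

For $E_7$ with $\mu=2$ we have $d=133$. The subdiagram $A_3+A_2+A_1$ gives $R\geq8+3$, hence $d\geq180$. For $E_8$ with $\mu=1$ we have $d=128$. The subdiagram $A_4+A_3$ gives $R\geq9$, hence $d\geq135$.

For $E_8$ with $\mu=2$ we have $d=248$, and the same subdiagram gives $R\geq15$. Since $l-R\leq248$, we get $l=256$, $R=17$ and $d(V^\perp)=9$. The three summands of $x^\perp$ now have $d=24$, $15$ and $9$. Lemma~\ref{reducible} gives $15+9\leq17$, a contradiction.
\end{proof}

\begin{thm}\label{step}
We have $\F=\F_0\circ\F_C$ for a polar foliation $\F_0$.
\end{thm}

\begin{proof}
Since $d(V)>1$, the line $V$ is normal to a mirror. So $X$ is the spherical cone with tip $o\in V$ over the face $X_0=X\cap V^\perp$. We have $d(V^\perp)=m+1\geq k\geq2$, so Lemma~\ref{quartic} gives a Clifford system $C$ with $M_+=\sigma^{-1}(o)$ and $M_-=\sigma^{-1}(X_0)$. Moreover $l>2R\geq2m$.

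Let $P\in\R_C$ and $y\in E_+(P)$ be unit vectors. The leaf through $y$ lies in $M_-$, so $N_y\subset\nu_y$. The mirror $V^\perp$ is invariant under $x\mapsto-x$, so the antipodal leaf also lies in $M_-$. Hence $M_-$ contains the great sphere $S(\nu_y)$. This sphere passes through every unit vector $\eta\in N_y$, and therefore $\nu_y\perp N_\eta$. By Lemma~\ref{span}, $\nu_y\perp E_+(P)$.

Thus the unit sphere of $E_+(P)$ is everywhere tangent to the leaves, and it lies in a single leaf. Denote its image in $X_0$ by $\sigma_0(P)$. Let $\F_0$ be the partition of the unit sphere of $\R_C$ into the fibers of $\sigma_0$.

Every point of $\bS^n$ has the form $\cos t\,q+\sin t\,Pq$, with $q$ in the leaf $M_+$, $|P|=1$ and $0\leq t\leq\pi/4$. As $t$ varies, this is a horizontal geodesic which ends in $E_+(P)$. So it projects to the segment from $o$ to $\sigma_0(P)$. By \eqref{ray}, the leaves of $\F$ are the preimages under $\pi_C$ of the rescaled members of $\F_0$. Finally, for fixed $q$ the isometry $P\mapsto Pq$ carries $\F_0$ to the slice foliation $\F_q$ on $S(\nu_q)$. Hence $\F_0$ is a polar singular Riemannian foliation.
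\end{proof}

\section{Conclusion}\label{conclusion}

Under the assumptions of Theorem~\ref{main} we have $k\geq2$, since foliations of codimension at most one are polar. By Proposition~\ref{nobad}, $X$ is good. By Propositions~\ref{round}, \ref{power} and~\ref{four}, it has constant curvature $1$ or $4$. Curvature $1$ would make the O'Neill tensor vanish, and $\F$ would be polar. So the curvature is $4$ and $n=2l-1$ with $l>128$. Theorem~\ref{step} finishes the proof.

In Theorem~\ref{bound}, $X$ is good because $k\geq3$. As before it has curvature $4$, and $n=2l-1$. We apply Lemma~\ref{reducible} at a point $x$ outside the mirrors, to a splitting of $x^\perp$ into $k$ lines. This gives $k-1\leq\rho(l)$.

The foliations listed in Theorem~\ref{summary} have orbifold quotients; for the third kind see Subsection~\ref{composed}. Conversely, let $X$ be an orbifold and let $\F$ be non-polar. If $\F$ has singular leaves, Theorem~\ref{main} applies. Otherwise $\F$ is a non-trivial regular Riemannian foliation. As $n\neq15$, it is given by an isometric action of $\R$ or $\mathbf{SU}(2)$ with discrete isotropy groups \cite{LW}. In the first case the action factors through $\mathbf U(1)$, because the leaves are closed.

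\begin{rem}
Our two obstructions do not reach below $n=256$. For $n=255$, the group $W$ of type $E_8$ acting on $\R^8\oplus\R$, with all multiplicities equal to $1$, satisfies the conclusions of Lemmas~\ref{reducible} and~\ref{multiplicity}. We do not claim that such a foliation exists.
\end{rem}

\end{document}
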